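# Approximating Closest and Farthest Pairs under Edit Distance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given $N$ words, one can find their closest pair, their diameter or their most central member under edit distance by comparing all pairs. We ask which approximation ratios allow one to do substantially better. Under the Orthogonal Vectors Conjecture, we show that a $(3-\varepsilon)$-approximation of the bichromatic closest pair needs $N^{2-o(1)}$ time, even for binary words of length $N^{o(1)}$. Likewise, $(3-\varepsilon)$-approximate nearest neighbour search needs almost linear query time after any polynomial preprocessing. Previously, near-quadratic bounds were known only for ratios tending to $1$. For the diameter, and under the Hitting Set Conjecture for the discrete center, we determine the optimal subquadratic ratio: it is $2$, which a trivial algorithm achieves. Moreover, for short words, any subquadratic algorithm with a ratio below these thresholds yields a subquadratic exact algorithm. All results follow from one encoding of Boolean formulas into edit distance, in which the relative shift of two words acts as a message in an interactive proof.

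## 1 Introduction

The *edit distance* $\mathrm{ed}(x,y)$ is the least number of insertions, deletions and substitutions that turn the word $x$ into the word $y$. Unlike the Hamming distance, it allows one word to slide along another. For example, $(01)^n$ and $(10)^n$ differ on every position, but their edit distance is $2$.

For a single pair of words, approximation makes the edit distance faster to compute [MR26], and an almost-linear approximation scheme has been announced [Ope26]. In sequence databases, however, one typically has a large number $N$ of words of modest length $L$, and looks for a closest pair, a nearest neighbour or a representative. The main cost is then the number of pairs. The embedding of Ostrovsky and Rabani [OR07] gives efficient nearest neighbour search with ratio $2^{O(\sqrt{\log L\log\log L})}$, and Indyk [Ind04] obtains constant ratios with space exponential in a power of $L$. For the diameter and the center, comparing one word with all the others gives ratio $2$.

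The known lower bounds are far from these ratios. Rubinstein [Rub18] showed, under the Orthogonal Vectors Conjecture, that for every $\delta>0$ there is an $\varepsilon(\delta)>0$ such that a $(1+\varepsilon(\delta))$-approximate bichromatic closest pair cannot be found in $O(N^{2-\delta})$ time. Related bounds are known for the monochromatic problem [KM20] and for the exact center [ABC+23]. These bounds are proved for the Hamming distance and transferred by an embedding; see [BDG+25]. That route cannot give near-quadratic hardness of closest pair for a fixed ratio above $1$, because locality-sensitive hashing solves the Hamming problem in subquadratic time for every such ratio [IM98]. To the best of our knowledge, it was open whether, say, ratio $1.01$ requires near-quadratic time under edit distance.

The closest earlier work in method is that of Chen, Goldwasser, Lyu, Rothblum and Rubinstein [CGL+19]. They used interactive proofs to show that exact and approximate closest pair are equivalent when similarity is the length of a longest common subsequence. There, the prover chooses among options listed in a word, and unused options cost nothing. Under edit distance, unused options must be deleted, and this cost destroys the gap.

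**Our Contribution.** Table 1 summarizes the results. The bounds for the diameter and the center are tight. The bound for the bichromatic closest pair reaches the triangle inequality barrier discussed in [Rub18], as does the classical bound for $\ell_\infty$ [Ind01].

*Table 1. Ratios that exclude time $N^{2-\delta}L^{O(1)}$. For nearest neighbours, they exclude query time $N^{1-\delta}L^{O(1)}$ after polynomial preprocessing. In column 3, $\varepsilon,\delta>0$ are arbitrary.*

| Problem | Known before | This paper | Conjecture | Ratio in $O(NL^2)$ time |
|---|---|---|---|---|
| Bichromatic closest pair | $1+\varepsilon(\delta)$ | $3-\varepsilon$ | OV | |
| Nearest neighbour | close to $1$ | $3-\varepsilon$ | OV | |
| Closest pair | $1+o(1)$ | $2-\varepsilon$ | OV | |
| Diameter | $1+\varepsilon(\delta)$ | $2-\varepsilon$ | OV | $2$ |
| Discrete center | exact | $2-\varepsilon$ | Hitting Set | $2$ |

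The reductions start from arbitrary formulas of size up to $2^{(\log N)^{\gamma}}$, for a constant $\gamma>0$. Consequently, they also reduce each exact problem to its approximate version (Theorem 5.4).

Our gadgets bear some resemblance to the reduction by which Gawrychowski, Manea and Siemer [GMS21] proved a quadratic lower bound for matching regular patterns with mismatches. In it, a coordinate gadget costs either one or three mismatches. Variables let the gadgets slide along a text that lists their possible partners repeatedly, and separators keep them in register. The optimal alignment thus makes a *choice*. In their setting the sliding is free, and the final gap is a single mismatch.

Our construction has two main components.

- **Sliding without variables.** We let *both* words list all options many times, and let the choice be their relative shift. Almost nothing remains unmatched, so a choice costs only a factor $1+\eta$, and choices can be nested.
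- **One against three for a whole circuit.** We build a gadget whose cost triples when a given circuit rejects.

Several ingredients come from elsewhere. Shifts and quotients of the Hamming cube appear in lower bounds for embedding and sketching edit distance [KN06, AK10]. Indicator vectors with parity constraints are standard in the hardness of decoding [ABSS97], and gates are encoded by a polynomial product in [GGPR13]. Lemma 4.1 is a known protocol [LFKN92, GKR15]. Its use between two parties follows [AW09, ARW17, CGL+19].

After the preliminaries, Section 3 presents the gadgets, Section 4 the encoding of formulas, and Section 5 the lower bounds.

**Future Work.** We do not settle whether some larger constant ratio for the closest pair is achievable in subquadratic time; Remark 5.5 shows where our method stops. Our hard words have length $2^{(\log\log N)^{O(1)}}$, whereas the bounds for ratios close to $1$ hold for length $O(\log N)$. It would be interesting to close this gap as well.

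## 2 Preliminaries

All words are binary, and logarithms are in base $2$. A word is *$z$-free* if it has no factor $0^z$. The Hamming weight of a vector $u$ is $\mathrm{wt}(u)$. We use three standard facts.

- **(E1)** $\mathrm{ed}(x,y)\ge\big||x|-|y|\big|$, and $\mathrm{ed}(xx',yy')\le\mathrm{ed}(x,y)+\mathrm{ed}(x',y')$.
- **(E2)** $\mathrm{ed}(uxv,uyv)=\mathrm{ed}(x,y)$.
- **(E3)** If $x=x_1\cdots x_n$, then $y$ has a factorization $y_1\cdots y_n$ with $\mathrm{ed}(x,y)=\sum_t\mathrm{ed}(x_t,y_t)$.

A *formula* is a binary tree of $\wedge$- and $\vee$-gates whose leaves are literals or constants. It has *size at most $S$* if it has at most $S$ leaves and at most $S$ variables; we assume $S\ge4$. By Spira's theorem [Spi71], an equivalent formula of depth $O(\log S)$ can be computed in polynomial time. A formula in the variables $w_1,\dots,w_n$ is *odd* if it is given in the form $w_1\wedge F'$.

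A *circuit* consists of binary NAND gates. Its *wires* are its inputs followed by its gates in topological order, and the last wire is the output. A circuit is *odd* if it rejects every input whose first bit is $0$.

We study the following problems.

> **Bichromatic Closest Pair: $\mathtt{BCP}$**
> **Input:** Lists $A,B$ of at most $N$ words from $\{0,1\}^L$.
> **Question:** Compute $\min_{a\in A,\,b\in B}\mathrm{ed}(a,b)$.

> **Closest Pair, Diameter, Discrete Center: $\mathtt{CP}$, $\mathtt{Diam}$, $\mathtt{Center}$**
> **Input:** Words $a_1,\dots,a_N\in\{0,1\}^L$.
> **Question:** Compute, respectively, $\min_{i\ne j}\mathrm{ed}(a_i,a_j)$, $\max_{i,j}\mathrm{ed}(a_i,a_j)$, and $\min_i\max_j\mathrm{ed}(a_i,a_j)$.

A $\gamma$-approximation returns a number between the answer and $\gamma$ times the answer. An algorithm that returns an approximately optimal pair or center yields such a number in $O(NL^2)$ additional time.

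Our reductions start from two problems defined by a formula $R(a,b)$.

> **Satisfying Pair and Satisfying Row: $\mathtt{Pair}_R$, $\mathtt{Row}_R$**
> **Input:** Sets $A,B\subseteq\{0,1\}^d$ of size at most $N$.
> **Question:** Respectively, does $\exists a\in A\ \exists b\in B:R(a,b)$ hold, and does $\exists a\in A\ \forall b\in B:R(a,b)$ hold?

Orthogonal Vectors (OV) is $\mathtt{Pair}_R$ for $R=\bigwedge_i(\neg a_i\vee\neg b_i)$. Hitting Set is $\mathtt{Row}_R$ for $R=\bigvee_i(a_i\wedge b_i)$. The *OV Conjecture* and the *Hitting Set Conjecture* [AVW16] state, for the respective problem, that there is no $\delta>0$ such that, for all constants $c$, it can be solved in $O(N^{2-\delta})$ time when $d=c\log N$. The former follows from the Strong Exponential Time Hypothesis [Wil05].

We work in the word RAM model. All reductions are deterministic, so the results apply to randomized algorithms under the randomized conjectures. Throughout, $\eta\le1/2$ is the reciprocal of a positive integer.

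## 3 Sliding Gadgets

### 3.1 Sums and choices

Fix integers $z\ge2$, $D\ge1$ and $k\ge1$. We call $D$ the *threshold*. Put $J=3D$ and $\ell=\lceil\log(2Jk)\rceil$. A *marker* is a word
$$1\,0^z\,1\,\iota_1\,1\,\iota_2\,1\cdots\iota_\ell\,1,\qquad \iota_1,\dots,\iota_\ell\in\{0,1\}.$$
Let each of $U_1,V_1,\dots,U_k,V_k$ be a concatenation of $J$ markers, with no marker used twice overall. For a word $x$ of length $L$, its *frame with label $\lambda$* is $\langle x\rangle_\lambda=U_\lambda xV_\lambda$. The length $L'$ of a frame satisfies
$$L'\ge J,\qquad L'/D=L/D+O(z+\log(2Dk)).\tag{1}$$

The first lemma says that a cheap alignment matches whole frames.

**Lemma 3.1.** Let $x_1,\dots,x_n,y_1,\dots,y_n$ be $z$-free words of length $L$, and let $\lambda_1,\dots,\lambda_n$ be labels. Then $X=\prod_t\langle x_t\rangle_{\lambda_t}$ and $Y=\prod_t\langle y_t\rangle_{\lambda_t}$ are $(z+1)$-free, and
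$$\mathrm{ed}(X,Y)\ge\sum_{t=1}^n\min\Big(3D,\ \min_{t':\,\lambda_{t'}=\lambda_t}\mathrm{ed}(x_t,y_{t'})\Big).$$

*Proof.* Markers begin and end with $1$. Hence $0^z$ occurs in $X$ and $Y$ only at its designated place in each marker. This gives the first claim, and it shows that every occurrence of a marker is a designated one.

By (E3), write $Y=Y_1\cdots Y_n$ with $\mathrm{ed}(X,Y)=\sum_tc_t$, where $c_t=\mathrm{ed}(\langle x_t\rangle_{\lambda_t},Y_t)$. Fix $t$ with $c_t<J$. Apply (E3) to the factorization of this frame into $x_t$ and its $2J$ markers. Fewer than $J$ pieces have positive cost. So some marker $\mu$ of $U_{\lambda_t}$ and some marker $\mu'$ of $V_{\lambda_t}$ are matched exactly. Their partners lie in frames $t'$ and $t''$ of $Y$, both with label $\lambda_t$, at the same offsets as in frame $t$.

The factor of $X$ between $\mu$ and $\mu'$ has the form $ux_tv$. The corresponding factor of $Y$ has length $|ux_tv|+(t''-t')L'$, and its distance from $ux_tv$ is at most $c_t<J\le L'$. By (E1), $t''=t'$. So this factor is $uy_{t'}v$, and (E2) gives $c_t\ge\mathrm{ed}(x_t,y_{t'})$. ∎

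With pairwise distinct labels, frames add distances. For a sequence $x=(x_1,\dots,x_k)$, let $\mathrm{sum}(x)=\prod_{r=1}^k\langle x_r\rangle_r$.

**Lemma 3.2.** If all $x_r$ and $y_r$ are $z$-free and have length $L$, then
$$\sum_r\min\big(3D,\mathrm{ed}(x_r,y_r)\big)\le\mathrm{ed}(\mathrm{sum}(x),\mathrm{sum}(y))\le\sum_r\mathrm{ed}(x_r,y_r).$$

*Proof.* The lower bound is Lemma 3.1. The upper bound follows from (E1) and (E2). ∎

With a single label, frames can slide. Let $k=1$ and $q\ge1$, and consider a family $x=(x_g)_{g\in\mathbb F_2^q}$ of words of length $L$. Put
$$T=\frac{2q}{\eta}\Big\lceil\frac{L'}{D}\Big\rceil,\qquad D^+=(1+\eta)T^qD,\qquad \mathrm{slide}(x)=\prod_{g\in\{0,\dots,T-1\}^q}\langle x_{g\bmod2}\rangle_1,$$
where the product is taken in lexicographic order. The number $D^+$ is an integer, and $|\mathrm{slide}(x)|/D^+\le L'/D$.

**Lemma 3.3.** Let all $x_g$ and $y_g$ be $z$-free and have length $L$.

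1. If some $\sigma\in\mathbb F_2^q$ satisfies $\mathrm{ed}(x_g,y_{g+\sigma})\le D$ for all $g$, then $\mathrm{ed}(\mathrm{slide}(x),\mathrm{slide}(y))\le D^+$.
2. If $0\le\theta\le3$ and $\mathrm{ed}(x_g,y_{g'})\ge\theta D$ for all $g,g'$, then $\mathrm{ed}(\mathrm{slide}(x),\mathrm{slide}(y))\ge(1-\eta)\theta D^+$.

*Proof.* Let $n=T^q$. For the first claim, regard $\sigma$ as an integer vector with entries $0$ and $1$. Match frame $g$ of the first word to frame $g+\sigma$ of the second whenever $g+\sigma$ lies in the box $\{0,\dots,T-1\}^q$. Translation preserves the lexicographic order, so this is an alignment. The matched frames cost at most $nD$ in total. Each word has at most $qn/T$ unmatched frames, and together these cost at most $2qnL'/T\le\eta nD$.

For the second claim, Lemma 3.1 gives the lower bound $n\theta D=\theta D^+/(1+\eta)\ge(1-\eta)\theta D^+$. ∎

### 3.2 A gadget for circuits

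We first express acceptance by a circuit as a minimum-weight problem in a linear space.

**Lemma 3.4.** Let $\Phi$ be a circuit with $t$ inputs and $s$ wires. Let $Q$ be the least power of two with $Q\ge2s/\eta$, and let $M=Q^3$. In time $2^t\,\mathrm{poly}(Q)$ one can compute a subspace $\mathcal C\subseteq\mathbb F_2^t\times\mathbb F_2^M$ with the following properties.

1. If $\Phi(x)=1$, then $(x,u)\in\mathcal C$ for some $u$ with $\mathrm{wt}(u)=Q$.
2. If $(x,u)\in\mathcal C$, $\Phi(x)=0$ and $x\ne0$, then $\mathrm{wt}(u)\ge2(1-\eta)Q$.
3. If, in addition, $\Phi$ is odd and $x_1=1$, then $\mathrm{wt}(u)\ge3(1-\eta)Q$.

*Proof.* Let $K$ be the field with $Q$ elements, and fix distinct $\beta_1,\dots,\beta_s\in K$. For a gate $j$, let $j'$ and $j''$ be the wires it reads. For an input $j$, put $j'=j''=j$. Let $v_j(x)\in\mathbb F_2$ be the value of wire $j$ on input $x$. Let $P_x$ and $P'_x$ be the polynomials over $K$ of degree less than $s$ with
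$$P_x(\beta_j)=v_{j'}(x),\qquad P'_x(\beta_j)=v_{j''}(x)\qquad(1\le j\le s).$$
Index the $M$ coordinates by triples $(\xi,a,b)\in K^3$. The coordinates with a given $\xi$ form *row* $\xi$. Let $u_x$ be the indicator vector of $\{(\xi,P_x(\xi),P'_x(\xi)):\xi\in K\}$, so that $u_x$ has exactly one $1$ in each row. Define
$$\mathcal C=\mathrm{span}\{(x,u_x):\Phi(x)=1\}.$$
A basis is found by enumeration and Gaussian elimination. Property 1 is immediate.

Now let $(x,u)=\sum_{y\in I}(y,u_y)$, where $I$ is a set of accepted inputs. Put
$$P=\sum_{y\in I}P_y,\qquad P'=\sum_{y\in I}P'_y,\qquad P''=\sum_{y\in I}P_yP'_y,\qquad \bar v_j=\sum_{y\in I}v_j(y)\in\mathbb F_2.$$
Every row of $u$ has weight congruent to $|I|$ modulo $2$. Since $K$ has characteristic $2$, for every $\xi$ we have
$$\sum_{a,b\in K}u(\xi,a,b)\cdot(a,b,ab)=\big(P(\xi),P'(\xi),P''(\xi)\big).\tag{2}$$

*Case 1: $|I|$ is even.* Suppose that at least $s$ rows are zero. Then (2) gives $P=0$, so $x_j=P(\beta_j)=0$ for every input $j$. Therefore, if $x\neq0$, more than $Q-s$ rows have weight at least $2$, and $\mathrm{wt}(u)\ge2(1-\eta)Q$.

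*Case 2: $|I|$ is odd.* Suppose that at least $2s$ rows have weight $1$. By (2), $PP'$ and $P''$ agree at $2s$ points. Both have degree less than $2s$, so they are equal. Evaluating at $\beta_j$ for a gate $j$ gives
$$\bar v_{j'}\bar v_{j''}=P''(\beta_j)=\sum_{y\in I}\big(1+v_j(y)\big)=1+\bar v_j.$$
Thus $\bar v$ is the computation of $\Phi$ on $x$. Its output is $\bar v_s=|I|\bmod2=1$. Therefore, if $\Phi(x)=0$, more than $Q-2s$ rows have weight at least $3$, and $\mathrm{wt}(u)\ge3(1-\eta)Q$.

This proves property 2. If $\Phi$ is odd, then $x_1=|I|\bmod2$. So $x_1=1$ puts us in Case 2, which proves property 3. ∎

Sliding now performs the minimization over $u$.

**Theorem 3.5.** For a circuit $\Phi$ with $t$ inputs and $s$ wires, there are a map $G_\Phi:\mathbb F_2^t\to\{0,1\}^L$ and an integer $D$ such that, for $w=x+y$:

1. if $\Phi(w)=1$, then $\mathrm{ed}(G_\Phi(x),G_\Phi(y))\le D$;
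2. if $\Phi(w)=0$ and $w\ne0$, then this distance is at least $2(1-\eta)^2D$;
3. if, in addition, $\Phi$ is odd and $w_1=1$, then it is at least $3(1-\eta)^2D$.

The words $G_\Phi(x)$ are $4$-free and computable in time $2^{\mathrm{poly}(s/\eta)}$. The numbers $L$ and $D$ depend only on $s,t,\eta$, and both $L/D$ and $\log D$ are at most $\mathrm{poly}(s/\eta)$.

*Proof.* Take $\mathcal C$ from Lemma 3.4, and let $H$ be a square matrix of order $t+M$ with kernel $\mathcal C$.

**First gadget.** For $x\in\mathbb F_2^t$ and $g\in\mathbb F_2^M$, write down $g$, followed by $3Q$ copies of the vector $H(x,g)$. Treat each bit of the result as a $2$-free word of length one, and apply $\mathrm{sum}$ with threshold $1$. Call the resulting $3$-free word $C(x,g)$. Its length is $\mathrm{poly}(Q)$.

By Lemma 3.2, the edit distance between two such words equals the Hamming distance between the underlying bit sequences. Thus, for $u=g+g'$,
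$$\mathrm{ed}\big(C(x,g),C(y,g')\big)=\mathrm{wt}(u)+3Q\cdot\mathrm{wt}\big(H(w,u)\big).$$
This equals $\mathrm{wt}(u)$ if $(w,u)\in\mathcal C$, and it is at least $3Q$ otherwise.

**Second gadget.** Let $G_\Phi(x)=\mathrm{slide}\big((C(x,g))_{g\in\mathbb F_2^M}\big)$, with threshold $Q$, and let $D=Q^+$ be the resulting threshold.

**Correctness.** If $\Phi(w)=1$, apply Lemma 3.3(1), taking as $\sigma$ the vector $u$ from Lemma 3.4(1). The lower bounds follow from Lemma 3.3(2), with $\theta=2(1-\eta)$ and $\theta=3(1-\eta)$ respectively. Finally, $T=\mathrm{poly}(Q)$ and $D=(1+\eta)T^MQ$. Together with (1), this gives the bounds on size and time. ∎

## 4 Encoding Formulas

The words of Theorem 3.5 are exponentially long in the size of the circuit. We will therefore apply it only to the small verifier of an interactive proof.

### 4.1 The protocol

Let $\mathbb F$ be a finite field of characteristic $2$. For $f:\{0,1\}^h\to\mathbb F_2$, its multilinear extension is
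$$\tilde f(a)=\sum_{y\in\{0,1\}^h}\mathrm{eq}(a,y)f(y),\qquad \mathrm{eq}(a,y)=\prod_i\big(a_iy_i+(1+a_i)(1+y_i)\big).$$
The map $f\mapsto\tilde f$ is linear and injective. Let $\mathrm{Tree}(f)$ be the value of the complete binary NAND tree of depth $h\ge1$ whose leaves carry the values of $f$.

We consider games with $m=h(h+1)/2$ rounds. In round $i$, the prover sends a polynomial $p_i$ of degree at most $3$, that is, an element of $\mathbb F^4$. Then a uniformly random coin $r_i\in\mathbb F$ is announced. Let $\rho(r)\in\mathbb F^h$ consist of the last $h$ coins.

**Lemma 4.1** (cf. [LFKN92, GKR15]). There is a predicate $\mathrm{Acc}(p,r,e)$, with a circuit constructible in time $\mathrm{poly}(h,\log|\mathbb F|)$, such that the following holds for every $f$ and for $e=\tilde f(\rho(r))$.

1. If $\mathrm{Tree}(f)=1$, an *honest* strategy satisfies $\mathrm{Acc}$ for all coins.
2. If $\mathrm{Tree}(f)=0$, every strategy satisfies $\mathrm{Acc}$ with probability at most $3m/|\mathbb F|$.

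*Proof.* Let $f_j:\{0,1\}^j\to\mathbb F_2$ give the values at depth $j$ of the tree, so $f_h=f$. Phase $j$, for $j=0,\dots,h-1$, starts with a claim $\tilde f_j(a)=c$. The initial claim is $f_0=1$. We have
$$\tilde f_j(a)=\sum_{y\in\{0,1\}^j}\Gamma(y),\qquad\Gamma(y)=\mathrm{eq}(a,y)\big(1+\tilde f_{j+1}(y,0)\,\tilde f_{j+1}(y,1)\big),$$
and $\Gamma$ has degree at most $3$ in each variable. The phase has $j+1$ rounds, whose coins we call $b_1,\dots,b_{j+1}$.

In round $i\le j$ of the phase, the honest message is
$$p(Y)=\sum_{y_{i+1},\dots,y_j\in\{0,1\}}\Gamma(b_1,\dots,b_{i-1},Y,y_{i+1},\dots,y_j).$$
The verifier checks that $p(0)+p(1)=c$ and replaces $c$ by $p(b_i)$.

In round $j+1$, the honest message is $p(Y)=\tilde f_{j+1}(b_1,\dots,b_j,Y)$. The verifier checks that $\mathrm{eq}(a,(b_1,\dots,b_j))(1+p(0)p(1))=c$. The next claim is $\tilde f_{j+1}(b_1,\dots,b_{j+1})=p(b_{j+1})$.

After the last phase, the verifier checks that the claimed value equals $e$. The predicate $\mathrm{Acc}$ says that all checks succeed.

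If the initial claim is true, the honest messages pass every check. If the current value of $c$ is wrong, the honest message fails the check of that round, so the prover must send a different polynomial. The two polynomials agree on at most three points, so the next value is wrong too, except with probability $3/|\mathbb F|$. A union bound over the rounds concludes the proof. ∎

### 4.2 The encoding

The next theorem is our main technical result.

**Theorem 4.2.** There is an absolute constant $c$ with the following property. Let $F$ be a formula of size at most $S$ in $n$ variables, let $0<\varepsilon<1$, and put $Z=2^{(\varepsilon^{-1}\log S)^c}$. There are positive integers $L,D\le Z$ and a map $E:\mathbb F_2^n\to\{0,1\}^L$ such that, for $w=x+y$:

1. if $F(w)=1$, then $\mathrm{ed}(E(x),E(y))\le D$;
2. if $F(w)=0$ and $w\ne0$, then $\mathrm{ed}(E(x),E(y))\ge(2-\varepsilon)D$;
3. if, in addition, $F$ is odd and $w_1=1$, then $\mathrm{ed}(E(x),E(y))\ge(3-\varepsilon)D$.

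The number $D$ and each word $E(x)$ can be computed in $O(Z)$ time.

*Proof.* Balance $F$, and conjoin a balanced tautology in which every variable occurs. By duplicating subformulas, turn the result into a complete tree of even depth $h=O(\log S)$, whose levels alternate between $\vee$ and $\wedge$, starting with $\vee$. Two such levels compute the same function as two levels of NAND gates. Hence
$$F(w)=\mathrm{Tree}(\Lambda w+f^0),$$
where the linear map $\Lambda$ copies variables to leaves, and $f^0$ accounts for negations and constants. As every variable occurs, $\Lambda$ is injective.

Put $m=h(h+1)/2$ and $\eta=1/\lceil3(m+3)/\varepsilon\rceil$. Let $\mathbb F$ be the smallest field of characteristic $2$ with $|\mathbb F|\ge(3m+h)/\eta$. We identify its additive group with $\mathbb F_2^{\log|\mathbb F|}$.

**The innermost gadgets.** For each $r\in\mathbb F^m$, let $\Phi_r$ be a circuit with input $(\pi,e,p)\in\mathbb F_2\times\mathbb F\times(\mathbb F^4)^m$ that evaluates
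$$\mathrm{Acc}\big(p,\ r,\ e+\widetilde{f^0}(\rho(r))\big).$$
If $F$ is odd, $\Phi_r$ also requires $\pi=1$, and is then odd. The values $r$ and $\widetilde{f^0}(\rho(r))$ are hard-wired. We pad all these circuits to a common size $\mathrm{poly}(h/\varepsilon)$, so that Theorem 3.5 gives them a common length $L_m$ and threshold $D_m$. For $g\in(\mathbb F^4)^m$, define
$$W_m(x;g,r)=G_{\Phi_r}\big(x_1,\ \widetilde{\Lambda x}(\rho(r)),\ g\big).$$
The arguments of $G_{\Phi_r}$ in $W_m(x;g,r)$ and $W_m(y;g',r)$ add up to
$$\big(w_1,\ \widetilde{\Lambda w}(\rho(r)),\ g+g'\big).\tag{3}$$
So $\Phi_r$ evaluates the verifier for the leaf values $\Lambda w+f^0$, with $p=g+g'$ as the prover's messages.

**Final assemblage.** For $i=m,\dots,1$, define
$$W_{i-1}(x;g_{<i},r_{<i})=\mathop{\mathrm{slide}}_{g_i\in\mathbb F^4}\ \mathop{\mathrm{sum}}_{r_i\in\mathbb F}\ W_i(x;g_{\le i},r_{\le i}).$$
Here $\mathrm{sum}$ uses the threshold $D_i$, and $\mathrm{slide}$ uses the threshold $|\mathbb F|D_i$. Let $D_{i-1}=(|\mathbb F|D_i)^+$. The parameter $z$ starts at $4$ and grows by one with each operation. All words at the same stage have the same length, so Lemmas 3.2 and 3.3 apply. Set $E(x)=W_0(x)$ and $D=D_0$.

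Fix $x$ and $y$. For sequences $g,g',r$ of length $i$, write
$$\Delta_i(g,g',r)=\mathrm{ed}\big(W_i(x;g,r),W_i(y;g',r)\big).$$

**Correctness when $F(w)=1$.** We show by downward induction on $i$ that $\Delta_i(g,g',r)\le D_i$ whenever $g+g'$ is the sequence of the first $i$ honest messages for the coins $r$.

For $i=m$, the circuit $\Phi_r$ accepts (3), so Theorem 3.5(1) applies. For the step from $i$ to $i-1$, let $\sigma$ be the honest message of round $i$. It depends only on $w$ and $r_{<i}$. For every $g_i$, with $g'_i=g_i+\sigma$, the induction hypothesis holds for all $r_i$. By Lemma 3.2, the two sums are within distance $|\mathbb F|D_i$. Lemma 3.3(1) then gives $\Delta_{i-1}\le D_{i-1}$. The case $i=0$ is property 1.

**Correctness when $F(w)=0$ and $w\ne0$.** Let $\alpha=3$ if $F$ is odd and $w_1=1$, and let $\alpha=2$ otherwise. Call a complete transcript $(p,r)$ *bad* if the verifier accepts it or if $\widetilde{\Lambda w}(\rho(r))=0$.

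For a transcript of $i$ rounds, let $b_i(p,r)$ be the maximum probability, over the prover's strategies, that it is completed to a bad one. Then $b_m\in\{0,1\}$, and
$$b_{i-1}=\max_{p_i}\ \mathbb E_{r_i}\,b_i.$$
The polynomial $\widetilde{\Lambda w}$ is nonzero and has degree at most $h$, and $\rho(r)$ is uniform whatever the prover does. By the Schwartz–Zippel lemma and Lemma 4.1(2), $b_0\le(h+3m)/|\mathbb F|\le\eta$.

Put $\alpha_i=\alpha(1-\eta)^{2+m-i}$. We claim that, for all $g,g',r$ of length $i$,
$$\Delta_i(g,g',r)\ge\alpha_i\big(1-b_i(g+g',r)\big)D_i.\tag{4}$$

For $i=m$, there is nothing to prove if the transcript is bad. Otherwise, the vector (3) is nonzero and $\Phi_r$ rejects it. So (4) follows from Theorem 3.5(2), or from Theorem 3.5(3) when $\alpha=3$.

Assume (4) for $i$, and fix the first $i-1$ entries of $g,g',r$. Take arbitrary $g_i$ and $g'_i$. The right-hand side of (4) is at most $3D_i$. So, by Lemma 3.2, the distance between the two corresponding sums is at least
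$$\sum_{r_i\in\mathbb F}\alpha_i\big(1-b_i(g+g',r)\big)D_i\ \ge\ \alpha_i(1-b_{i-1})\,|\mathbb F|D_i.$$
Lemma 3.3(2), with $\theta=\alpha_i(1-b_{i-1})$, now gives (4) for $i-1$.

For $i=0$ we obtain
$$\mathrm{ed}(E(x),E(y))\ge\alpha(1-\eta)^{m+3}D\ge(\alpha-\varepsilon)D,$$
which proves properties 2 and 3.

**The size of the encoding.** Choose $P=\mathrm{poly}(h/\varepsilon)$ larger than a suitable absolute constant and than each of $m$, $1/\eta$, $4\log|\mathbb F|$, $\log D_m$ and $L_m/D_m$. We perform $2m$ operations, and $z\le2m+4$ throughout. After a $\mathrm{sum}$, regard $|\mathbb F|D_i$ as the current threshold.

We claim that the logarithm of the current threshold never exceeds $P^3$, and that the ratio of length to threshold never exceeds $P^5$. While both bounds hold, (1) shows that one operation increases the ratio by $O(P^3)$. In particular, $T=P^{O(1)}$, so one operation increases the logarithm of the threshold by $O(P\log P)$. After at most $2P$ operations, the two quantities are $O(P^2\log P)$ and $O(P^4)$ respectively. The claim follows by induction.

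Thus $L,D\le2^{\mathrm{poly}(h/\varepsilon)}$. The word $E(x)$ contains at most $L$ innermost gadgets. Each of them, including the evaluation of the multilinear extensions, takes $2^{\mathrm{poly}(h/\varepsilon)}$ time. Since $h=O(\log S)$, the theorem follows. ∎

## 5 Lower Bounds

Call an algorithm *$\delta$-fast*, for $0<\delta\le1$, if it runs in $N^{2-\delta}L^{O(1)}$ time.

**Theorem 5.1.** Fix $\varepsilon,\delta\in(0,1)$, and let $R$ be a formula of size at most $S$.

1. Suppose that there is a $\delta$-fast $(3-\varepsilon)$-approximation for $\mathtt{BCP}$, or a $\delta$-fast $(2-\varepsilon)$-approximation for $\mathtt{CP}$ or $\mathtt{Diam}$. Then $\mathtt{Pair}_R$ can be solved in $N^{2-\delta}2^{(\log S)^{O(1)}}$ time.
2. Suppose that there is a $\delta$-fast $(2-\varepsilon)$-approximation for $\mathtt{Center}$. Then $\mathtt{Row}_R$ can be solved within the same time bound.

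*Proof.* We may assume $|A|,|B|\ge2$. We use a formula $F(\tau,a,b)$ whose first variable is $\tau$, and apply Theorem 4.2 with $\varepsilon/2$. Encode $a\in A$ as $E(0,a,0)$ and $b\in B$ as $E(1,0,b)$. This takes $N2^{(\log S)^{O(1)}}$ time.

The encoded vectors of a pair from $A\times B$ add up to $(1,a,b)$. Two distinct vectors from $A$ add up to $(0,a+a',0)\ne0$, and two from $B$ to $(0,0,b+b')\ne0$. Call two words *close* if their distance is at most $D$, and *far* if it is at least $(2-\varepsilon/2)D$.

*Case $\mathtt{BCP}$.* Take the odd formula $F=\tau\wedge R(a,b)$. A pair from $A\times B$ is close if it satisfies $R$. Otherwise its distance is at least $(3-\varepsilon/2)D$.

*Case $\mathtt{CP}$.* Take the same $F$, and merge the two lists. Pairs within $A$ or within $B$ are far. So the satisfying pairs are close, and all other pairs are far.

*Case $\mathtt{Diam}$.* Take $F=\neg\tau\vee\neg R(a,b)$, and merge the lists. The satisfying pairs are far, and all other pairs are close.

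*Case $\mathtt{Center}$.* Take $F=(\tau\wedge R(a,b))\vee(\neg\tau\wedge\bigwedge_i\neg b_i)$, and merge the lists. Pairs within $A$ are close, and pairs within $B$ are far. So each word from $B$ is far from some word. The word for $a\in A$ is close to all words if $R(a,b)$ holds for every $b\in B$, and is far from some word otherwise.

In each case, the assumed approximation separates the two possible outcomes. ∎

**Theorem 5.2.** Let $\varepsilon,\delta\in(0,1)$. Unless the OV Conjecture fails, there is no $\delta$-fast $(3-\varepsilon)$-approximation for $\mathtt{BCP}$, and no $\delta$-fast $(2-\varepsilon)$-approximation for $\mathtt{CP}$ or $\mathtt{Diam}$. Unless the Hitting Set Conjecture fails, there is no $\delta$-fast $(2-\varepsilon)$-approximation for $\mathtt{Center}$. These statements hold already for $L\le2^{(\log\log N)^{O(1)}}$.

On the other hand, $\mathtt{Diam}$ and $\mathtt{Center}$ have $2$-approximations running in $O(NL^2)$ time.

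*Proof.* For the lower bounds, apply Theorem 5.1 with $S=O(\log N)$.

For the upper bounds, compute $e=\max_j\mathrm{ed}(a_1,a_j)$. By the triangle inequality, the diameter lies in $[e,2e]$ and the value of $\mathtt{Center}$ lies in $[e/2,e]$. ∎

The same hardness follows from a much weaker assumption. Take a formula with $n$ variables, split the variables into two halves, and let $A$ and $B$ list all assignments to the halves. By Theorem 5.1, any of the first three algorithms would decide satisfiability of formulas of size $2^{n^\gamma}$ in $2^{(1-\delta/2)n+o(n)}$ time, for an absolute constant $\gamma>0$.

Next, we consider data structures.

**Corollary 5.3.** Let $\varepsilon,\delta\in(0,1)$ and $c\ge1$. Unless the OV Conjecture fails, one cannot preprocess $N$ binary words of length $L$ in $O((NL)^c)$ time so that a $(3-\varepsilon)$-approximate nearest neighbour under edit distance can be found in $O(N^{1-\delta}L^c)$ time.

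*Proof.* Given an instance of $\mathtt{BCP}$, split $A$ into groups of at most $\lceil N^{1/(2c)}\rceil$ words and preprocess each group. This takes $N^{3/2}L^{O(1)}$ time. Query each group with each word of $B$, compute the distance to each returned word, and output the minimum. This takes $N^{2-\delta/(2c)}L^{O(1)}$ time and gives a $(3-\varepsilon)$-approximation, contradicting Theorem 5.2. ∎

Our last result needs no conjecture. It shows that, for words of length $2^{(\log N)^{o(1)}}$, approximating below the thresholds is as hard as solving the problems exactly.

**Theorem 5.4.** Let $\varepsilon,\delta\in(0,1)$. If $\mathtt{BCP}$ has a $\delta$-fast $(3-\varepsilon)$-approximation, then it can be solved exactly in $N^{2-\delta}2^{(\log L)^{O(1)}}$ time. The same holds for each of $\mathtt{CP}$, $\mathtt{Diam}$ and $\mathtt{Center}$, with $2-\varepsilon$ in place of $3-\varepsilon$.

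*Proof.* For $0\le k\le L$, the condition $\mathrm{ed}(a,b)\le k$ is a reachability condition in the usual alignment graph, extended by a counter for the number of edits. This graph has $O(L^3)$ vertices, its paths have length at most $2L$, and the presence of each edge depends on at most two input bits. Recursively guessing the middle vertex of a path gives a formula $R_k$ of size $2^{O(\log^2L)}$ for the condition.

Remove duplicate words; for $\mathtt{CP}$, first return $0$ if there are any. Then apply Theorem 5.1 for every $k$, as follows.

- For $\mathtt{BCP}$, solve $\mathtt{Pair}_{R_k}$.
- For $\mathtt{CP}$, solve $\mathtt{Pair}_{R_k\wedge(a\ne b)}$ with $B=A$.
- For $\mathtt{Diam}$, solve $\mathtt{Pair}_{\neg R_k}$ with $B=A$.
- For $\mathtt{Center}$, solve $\mathtt{Row}_{R_k}$ with $B=A$.

The answers determine the exact value. For randomized algorithms, repeat each call $O(\log L)$ times and take the majority. ∎

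**Remark 5.5.** The constant $3$ cannot be improved by any reduction that, like ours, encodes each vector independently of the instance and separates all orthogonal pairs from all others. The coordinate pairs $(1,0)$, $(0,0)$ and $(0,1)$ are orthogonal, while $(1,1)$ is not. The first three form a path of length three between the two members of the fourth. So, in every metric, if orthogonal pairs are within distance $D$, then some non-orthogonal pair is within distance $3D$.
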